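# Constant Factor Approximation for Uniform Hard Capacitated Knapsack Median without Violations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial time constant factor approximation for the knapsack median problem with hard uniform capacities. The solution respects both the budget and the capacities. The algorithm of Grover, Gupta, Khuller and Pancholi exceeds them by factors $1+\epsilon$ and $2+\epsilon$ respectively. Our method also applies to uniform capacitated $k$-facility location. In particular, it gives a constant factor approximation without violations for uniform capacitated $k$-median, where the best previous ratio was $O(\log k)$.

**Keywords:** Capacitated Knapsack Median, Capacitated $k$-Median, Capacitated $k$-Facility Location

## 1 Introduction

An instance of the capacitated knapsack median problem (CKnM) with hard uniform capacities has clients $\mathcal C$, facilities $\mathcal F$ and a metric $c$ on them. It also has an integer capacity $u$, integer facility costs $f_i\ge0$ and an integer budget $\mathcal B$. We must open facilities of total cost at most $\mathcal B$, each at most once, and assign the clients so that no open facility receives more than $u$ of them. The objective is the sum of the assignment distances.

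Grover, Gupta, Khuller and Pancholi [11] obtained a constant ratio using capacity $(2+\epsilon)u$ and budget $(1+\epsilon)\mathcal B$. We remove both violations.

**Theorem 1.** *Hard uniform capacitated knapsack median has a deterministic polynomial time $O(1)$-approximation that violates neither the capacities nor the budget.*

This is best possible up to the value of the constant, since even uncapacitated $k$-median is hard to approximate below $1+2/e$ [13]. Our constant is very large, and we have not optimized it.

In capacitated $k$-facility location (C$k$FLP), at most $k$ facilities may be opened, and their opening costs are added to the objective.

**Theorem 2.** *Hard uniform capacitated $k$-facility location has a deterministic polynomial time $O(1)$-approximation that opens at most $k$ facilities and respects the capacities.*

Zero opening costs give capacitated $k$-median (C$k$M).

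**Corollary 1.** *Uniform capacitated $k$-median, with hard or soft capacities, has a deterministic polynomial time $O(1)$-approximation without violations.*

### 1.1 Motivation and Challenges

A constant ratio for C$k$M without violations has long been sought, even for uniform capacities [17]. Papers from late 2026 still list the question as open [7, 8, 23]. The natural LP has unbounded integrality gap even if either the capacities or the cardinality may be exceeded by a factor below 2.

Earlier algorithms form groups of facilities and use the permitted violation to absorb a rounding error in each group. Without violation, an error can only be absorbed by capacity that would otherwise be unused. We do not know where an optimal solution leaves capacity unused, and it may leave none. Errors then have to be cancelled over many distance scales, without paying the optimum once per scale.

### 1.2 Related Work

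For uniform C$k$M, Charikar et al. [6] obtained a constant ratio with capacity violation 3. Byrka et al. [3] reached $2+\epsilon$, also for C$k$FLP. Li [17, 18] obtained constant ratios with $(1+\epsilon)k$ facilities. Capacity violation $1+\epsilon$ is due to Byrka, Rybicki and Uniyal [4] for uniform capacities, and to Demirci and Li [9] in general.

Dai and Li [8] recently treated both kinds of $(1+\epsilon)$-violation for general hard capacities in time $\mathrm{poly}(n,1/\epsilon)$. Cheng, Mo and Ding [7] obtained ratio $O(1+\log(1/\epsilon))$ for uniform capacities with $(1+\epsilon)k$ facilities. Without violation, the best polynomial time ratio in general metrics was $O(\log k)$ [1].

For uncapacitated knapsack median, Krishnaswamy et al. [15] gave a constant ratio with a small budget violation, which Kumar [16] removed. For CKnM we know of no constant factor result improving on [11].

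### 1.3 Our techniques

We maintain an estimate of the *slack*, the capacity left unused by a fixed optimal solution. Each round either solves the instance or finds a linear inequality that improves the estimate. This follows the round-or-cut method [5, 2, 17], with relaxation steps [21] in place of the ellipsoid method.

**High Level Ideas:** Scale the capacity to 1. Around each point there are three ranges of distances.

1. While a ball contains little slack, the demand must be close to an integer vector in transportation distance. We compute such a vector, the *skeleton*, by repeatedly contracting balls in which the current vector fits badly. The optimum must pay inside these balls, and contraction prevents it from being charged again and again. This is the main new step.
2. While a ball contains a constant amount of slack, a laminar family of clusters describes the transportation cost up to a constant factor.
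3. Beyond that range, there is enough slack to absorb the rounding error of a whole meta-cluster.

Together these give a circulation problem with one budget constraint, which we solve by cycle cancelling.

Several ingredients have precedents. Growing and merging balls resembles the moats of Goemans and Williamson [10] and the vortex balls of Jerrard [14] and Sandier [22]. Our clusters are related to the black components of [18, 9, 8]. We group them by filtering [19, 6], and take the term meta-cluster from [11]. Cancelling cycles of bounded cost to meet a budget exactly was used for disjoint paths by Guo et al. [12].

## 2 Capacitated Knapsack Median Problem

A solution is determined by a vector $y\in\{0,1\}^{\mathcal F}$ with $\sum_i f_iy_i\le\mathcal B$. The best assignment is then a minimum cost flow. Since $u$ is an integer, it suffices to exhibit a cheap fractional assignment.

### 2.1 Simplifying the problem instance

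We assume that the instance is feasible and that $u\le|\mathcal C|$. Divide demands, capacity and objective by $u$, so that each client has demand $1/u$ and each facility has capacity 1. Add four dummy facilities of cost zero. Let $V$ be the disjoint union of the clients and all facilities, let $n=|V|$, and let $\mu\in\mathbb R^V$ be the demand vector.

By trying powers of two, guess $\Delta$ with $2\,\mathrm{OPT}\le\Delta\le4\,\mathrm{OPT}$. If $\mathrm{OPT}=0$, take $\Delta>0$ so small that our final bound forces cost zero. We stop each run at the time bound proved below and return the best feasible output.

Let $\Lambda=C_0n\Delta$, where the integer constant $C_0\ge1000$ is chosen last. For distinct points put
$$d(x,x')=\min\{c(x,x')+\Delta/(2n),\ \Lambda\},$$
and place each dummy at distance $\Lambda$ from every other point. The optimal solution costs at most $\Delta$ in $d$. Conversely, an integral assignment of cost below $C_0\Delta$ uses no pair at distance $\Lambda$. It therefore avoids the dummies and costs no more in $c$. So it suffices to reach cost $O(\Delta)$ in $d$. The hidden constants in our cost bounds never depend on $C_0$.

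**Transportation norms.** For $\rho\in\mathbb R^V$, write $\rho=\rho^+-\rho^-$ and $\rho(S)=\sum_{x\in S}\rho(x)$. Closed and open balls are $B(x,t)$ and $B^\circ(x,t)$.

Fix a pseudometric on $V$ and a 1-Lipschitz function $g\ge0$. A *test under $g$* is a 1-Lipschitz function $\psi$ with $|\psi|\le g$. Let $\|\rho\|_g$ be the maximum of $\langle\psi,\rho\rangle$ over these tests, and let $\|\rho\|^+_g$ be the maximum over the nonnegative ones. We omit the subscript when $g=\infty$.

A *plan* for $\rho$ matches part of $\rho^+$ with an equal amount of $\rho^-$, paying the distance for each unit. Let $e$ be the unmatched part of $\rho$. By LP duality,
$$\|\rho\|_g=\min\big(\text{matching cost}+\langle g,|e|\rangle\big),\qquad \|\rho\|_g^+=\min\big(\text{matching cost}+\langle g,e^+\rangle\big).$$
Integer vectors have integral optimal plans. The service cost of $y$ is $\|\mu-y\|^+$. We will also use
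$$\|\rho\|_{\max(g_1,\dots,g_k)}\le2\sum_i\|\rho\|_{g_i}.\tag{1}$$
To see this, truncate a test at $\pm\max(0,g_1,\dots,g_i)$ for $i=0,\dots,k$. The difference between truncations $i$ and $i-1$ is 2-Lipschitz and has absolute value at most $g_i$.

**Estimating the slack.** Fix an optimal solution $y^*$, with the dummies open and unused. Let $s^*$ be its vector of unused capacities. Then
$$\|\mu+s^*-y^*\|\le\Delta,\qquad\|\mu-y^*\|^+\le\Delta.\tag{2}$$
An *estimate* is a vector $s\in[0,1]^V$ equal to 1 on the dummies. Put $\gamma=\Delta/\Lambda$. A *cut* for $s$ is a nonzero vector $a$ with $\langle a,s^*-s\rangle\ge\gamma\|a\|_\infty$.

**Lemma 1.** *Given an estimate $s$, we can find in polynomial time either a cut or a solution within budget of cost $O(\Delta)$.*

*Proof of Theorem 1.* Start with the indicator vector of the dummies and apply Lemma 1 repeatedly. Scale each cut to $\|a\|_\infty=1$ and round its entries towards zero to multiples of $\gamma/(4n)$. Then $\langle a,s^*-s\rangle\ge3\gamma/4$.

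Replace $s$ by the nearest estimate to $s+\gamma a/n$. This decreases $\|s-s^*\|_2^2$ by at least $\gamma^2/(2n)$. That quantity starts at no more than $n$, so there are $O(n^4)$ rounds. All estimates lie on a fixed grid and have polynomial bit length. ∎

The rest of Section 2 proves Lemma 1. Fix $s$. For a small constant $\eta>0$, chosen in Lemma 6, define
$$r(x)=\min\{t:s(B(x,t))>\eta\},\qquad R(x)=\min\{t:s(B(x,t))\ge4\}.$$
Both functions are 1-Lipschitz and at most $\Lambda$, and $R>0$.

### 2.2 Light vectors

This subsection holds in any pseudometric $d$. For a point or set $X$, write $\mathrm{cone}(X,t)=(t-d(X,\cdot))^+$. Call $\rho$ *$(\alpha,g)$-light* if
$$\|\rho\|_{\mathrm{cone}(x,t)}\le\alpha t\qquad\text{for all }x\in V,\ 0<t\le g(x).$$
Fix $\varepsilon=1/120$. The next lemma shows that a light vector cannot cancel much of an integer vector.

**Lemma 2.** *If $\rho$ is $(2\varepsilon,g)$-light and $\delta\in\mathbb Z^V$, then*
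$$\|\delta\|_g^+\le20\|\delta-\rho\|_g^+,\qquad\|\delta\|_g\le40\|\delta-\rho\|_g.$$

*Proof.* The second bound follows by applying the first with both signs. Put $h=g/10$ and $Z=\|\delta\|_h^+\ge\|\delta\|_g^+/10$.

Take an integral optimal plan for $Z$. Its $k$-th positive unit, at $v_k$, is either matched to a negative unit at $w_k$ for $c_k=d(v_k,w_k)$, or left unmatched for $c_k=h(v_k)$. Thus $\sum_kc_k=Z$.

Let $\psi$ be the pointwise least nonnegative 1-Lipschitz function satisfying $\psi(v_k)\ge\psi(w_k)+c_k$ for matched units and $\psi(v_k)\ge c_k$ for unmatched ones. By complementary slackness, an optimal test satisfies these constraints and vanishes at unmatched negative units. Hence $\psi$ exists, $\psi\le h$, and $\langle\psi,\delta\rangle=Z$.

Suppose $\psi(x)>0$. A simple path of tight constraints leads from $x$ to a zero of $\psi$ or to an unmatched positive unit. Otherwise we could lower $\psi$ on all points reachable in this way.

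View the path as a walk of height $\psi$. Tight Lipschitz constraints ascend at unit rate, and matched pairs descend at unit rate. An unmatched unit gives a final descent of length $c_k$. Let $L\ge\psi(x)$ be the total length, and set $t_x=\min\{L,2h(x)\}\ge\psi(x)$.

If $t_x=L$, the height after length $t_x$ is zero. Otherwise it is at most $h(x)+t_x/10=0.6t_x$, because $h$ is $\frac1{10}$-Lipschitz. In both cases at least a fifth of this initial part is descending. Therefore
$$\sum_{k:\,v_k\in B(x,t_x)}c_k\ge t_x/5.$$

Scan these points by nonincreasing $t_x$. Keep $x$ if $d(x,x')>t_x+t_{x'}$ for every point $x'$ already kept. The kept balls are disjoint, so their radii sum to at most $5Z$.

Every scanned point $x$ is within $2t_{x'}$ of a kept $x'$ with $t_{x'}\ge t_x$. So $\psi$ lies below the maximum of the functions $\mathrm{cone}(x',3t_{x'})$ over kept points. Since $3t_{x'}\le g(x')$, lightness and (1) give $\langle\psi,\rho\rangle\le2\cdot2\varepsilon\cdot15Z=Z/2$. Hence $Z/2\le\langle\psi,\delta-\rho\rangle\le\|\delta-\rho\|_g^+$. ∎

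### 2.3 Constructing the Skeleton

We now look for an integer vector $\bar z$ and a vector $0\le\sigma\le s$ with $\|\mu+\sigma-\bar z\|_r=O(\Delta)$.

#### 2.3.1 The contraction process

Form a geometric graph $\Gamma$ on $V\cup\{o\}$. Join each pair $x,x'\in V$ by a segment of length $d(x,x')$, and join each $x$ to $o$ by a segment of length $r(x)$. Its path pseudometric $d_0$ satisfies
$$d_0(x,o)=r(x),\qquad d_0(x,x')=\min\{d(x,x'),r(x)+r(x')\}.$$
Thus tests under $r$ correspond to functions that are 1-Lipschitz for $d_0$ and vanish at $o$.

To *contract* a ball is to give length zero to the part of $\Gamma$ inside it. To *link* two vertices is to add an edge of length zero between them. Level $j$ of the algorithm turns $d_j$ into $d_{j+1}$ by these operations. We write $B_j$ for balls in $(\Gamma,d_j)$, and $\Omega_j$ for the union of the balls contracted before level $j$. A test under a cone extends from $V$ to $\Gamma$ by Lipschitz extension [20] followed by truncation.

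Put $K=500$ and $l_j=K^j\Delta/(2n)$. Let $J$ be the first index with $K^3l_J>\Lambda$. We maintain:

- An integer vector $z$, initially zero.
- A graph $H$ on $V\cup\{o\}$, with lengths measured in $d_0$. Initially it has the edges $xo$ with $r(x)=0$. We always write $D$ for the vertex set of the component of $o$. Adding edges to $H$ does not change $d_j$.
- A set $A_j$ of *active* points, with $A_0=V\setminus D$.

A point $x\in V$ is *eligible* at level $j$ if $d_j(x,D)\ge K^3l_j$. The procedure $\mathrm{Lift}(x,x')$ of Lemma 3 below returns edges that connect $x$ and $x'$ when added to $H$.

**Algorithm 1.** For $j=0,\dots,J$:

1. *Grounding.* Repeat the following operations while either applies, removing from $A_j$ every point that enters $D$.
   - (a) If $x\in A_j$ is not eligible, add $\mathrm{Lift}(x,x')$ to $H$, where $x'$ is a $d_j$-nearest point of $D$.
   - (b) If $x$ is eligible and $s(B_j(x,K^2l_j))>\eta$, this ball contains some $x'\in V$ with $d(x,x')\ge r(x)$. Add to $H$ both $\mathrm{Lift}(x,x')$ and a shortest edge from $x$ to $D$.
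2. *Rounding.* For $v\in A_j$ let $\chi_v=(1-2d_j(v,\cdot)/l_j)^+$. Add to $z(v)$ the integer nearest to $\langle\chi_v,\mu-z\rangle$. Then put $\rho_j=\mu-z$ and $\Phi_j(X,t)=\|\rho_j\|_{\mathrm{cone}(X,t)}$, computed in $d_j$.
3. *Marking.* An eligible point $x$ is *hot* if $\Phi_j(x,3l_{j+1})>\varepsilon l_j/8$. Mark the eligible points that are hot or were declared loud at level $j-1$. Let $N_j$ be a maximal set of marked points at pairwise distance more than $8l_{j+1}$.
4. *Contracting.* All distances in this step refer to $d_j$.
   - Contract the *large balls* $B_j(v,9l_{j+1})$ for $v\in N_j$. Link points of $N_j$ at distance at most $21l_{j+1}$. Let $A_{j+1}$ contain one point from each linked component of $N_j$.
   - For each unmarked $v\in A_j$, contract the *small ball* $B_j(v,\tau_v)$, where $\tau_v\in[0,l_j]$ maximizes $\Phi_j(v,\tau)-\varepsilon\tau/2$.
   - Let $P_j$ be the set of centers of all these balls. Declare $v\in P_j$ *loud* if $\Phi_j(v,K^2l_j/2)>l_j$.

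All points of $P_j$ are eligible. At level $J$ nothing is eligible, so Step 1 empties $A_J$ and nothing else changes.

The algorithm runs in polynomial time. In particular, between consecutive values of $d_j(v,\cdot)$ on $V$, finding $\tau_v$ is an LP. Its vertices are half-integral combinations of $l_j$ and the distances, so bit lengths stay polynomial.

The *size* $\lambda(v)$ of a point is the largest $l_{i+1}$ with $v\in P_i$ so far, or $l_0$ if there is none. Put $\lambda(o)=0$.

**Lemma 3.** *Suppose $d_j$ has been constructed and $x,x'$ lie in different components of a graph $H$ on $V\cup\{o\}$. We can compute a set $S$ of points from distinct further components, numbers $\lambda_v\le\min\{\lambda(v),l_j\}$ for $v\in S$, and an edge set $T=\mathrm{Lift}(x,x')$ that merges exactly the components meeting $S\cup\{x,x'\}$, such that*
$$d_0(T)\le d_j(x,x')+42\Big(l_j+\sum_{v\in S}\lambda_v\Big).$$

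*Proof.* Start with $T=\{xx'\}$ and $S=\emptyset$, and proceed for $i=j-1,\dots,0$.

Replace each edge of $T$ by a $d_{i+1}$-shortest path, cut into hops at the centers of the level $i$ balls it uses. Each hop is at most $21l_{i+1}$ longer in $d_i$. For each newly visited component of $H$, add one visited center $v$ to $S$, with $\lambda_v=l_{i+1}$. Keep only a spanning tree of hops on the visited components.

This tree has $|S|+1$ edges, so the length grows by at most $21l_{i+1}(|S|+1)$. Summing the geometric series gives the bound. ∎

**Lemma 4.** *Let $g_j=\min\{l_j,\ d_j(\cdot,A_j),\ d_j(\cdot,D)/(4K^3)\}$. Throughout Steps 1–3 of level $j$, the following hold in $d_j$:*

*(i) points of $A_j$ are at pairwise distance at least $l_j$;*

*(ii) $\mu-z$ is $(\varepsilon,g_j)$-light, and $s(B_j^\circ(x,g_j(x)))\le\eta$ for all $x\in V$.*

*Proof.* Initially (i) holds by the lower bound on distances, and $g_0=0$ on $V$. Step 1 only decreases $g_j$. Step 2 changes $z$ only on $A_j$, where the relevant tests vanish. It remains to pass from level $j$ to level $j+1$.

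An unmarked active point $v$ is not hot. Thus $\varepsilon\tau_v/2\le\Phi_j(v,\tau_v)\le\varepsilon l_j/8$, and $\tau_v\le l_j/4$. The small balls therefore have diameter at most $l_j/2$ and are at least $l_j/2$ apart. If $d'$ is obtained by contracting only them, then
$$d_j\le2d'+l_j/2.\tag{3}$$
Large balls of different linked components are more than $3l_{j+1}$ apart in $d_j$. So (3) proves (i).

For (ii), let $0<t\le g_{j+1}(x)$ and $U=B_{j+1}^\circ(x,t)$. Let $\psi$ be a test under $\mathrm{cone}(x,t)$ in $d_{j+1}$. The set $U$ misses the large balls, so the ball and the cone are the same in $d'$. There are three cases.

*Case 1: $t\ge l_j/4$.* Then $x$ was eligible. It lies in no large ball, so it was not hot. By (3), $\psi$ is a test under $\mathrm{cone}(x,3l_{j+1})$ in $d_j$, and $U\subseteq B_j(x,3l_{j+1})$. Hence $\langle\psi,\rho_j\rangle\le\varepsilon l_j/8\le\varepsilon t$, and Step 1(b) ensures $s(U)\le\eta$.

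*Case 2: $t<l_j/4$ and $U$ meets a small ball $B_j(v,\tau)$.* Then $\psi$ is constant on that ball. Since the other small balls are more than $2t$ away,
$$|\psi|\le\big(2t-(d_j(v,\cdot)-\tau)^+\big)^+.$$
Add to $\psi$ an optimal test for $\Phi_j(v,\tau)$. One summand varies only outside the ball and the other only inside it. The sum is therefore a test under $\mathrm{cone}(v,\tau+2t)$ in $d_j$. By the choice of $\tau$,
$$\langle\psi,\rho_j\rangle\le\Phi_j(v,\tau+2t)-\Phi_j(v,\tau)\le\varepsilon t.$$
Also $U\subseteq B_j(v,l_j)$ and $v$ was eligible, so $s(U)\le\eta$.

*Case 3: $t<l_j/4$ and $U$ meets no small ball.* Then $U$ is a $d_j$-ball. It misses $A_j$, because every active point lies in a large or small ball. So $t\le g_j(x)$ and the induction hypothesis applies. ∎

#### 2.3.2 Charging the contractions to the optimum

For each client, spread $1/u$ times the length measure along the segment to its facility in the optimal solution. This defines a measure $\nu$ on $\Gamma$ of total mass at most $\Delta$. For $W\subseteq\Gamma$ put
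$$E_j(W)=\nu(W\setminus\Omega_j)+l_js^*(W).$$
The constants in the next two proofs do not depend on $\eta$.

**Lemma 5.** *If the points of $X$ are eligible after Step 1 of level $j$ and $t\le K^2l_j/2$, then $\Phi_j(X,t)=O\big(E_j(B_j(X,t+2l_j))\big)$.*

*Proof.* Work in $d_j$. Write $l=l_j$, $E=E_j(B_j(X,t+2l))$ and $h=\mathrm{cone}(X,t+2l)$. Let $\delta=y^*-z$, so that $\rho_j-\delta=\mu-y^*$.

Along an assignment segment, a test under $h$ varies only inside $B_j(X,t+2l)\setminus\Omega_j$, and at no more than unit rate. Its absolute value is at most $K^2l$. Thus $\|\rho_j-\delta\|_h=O(E)$. With $g=\min\{g_j,h\}$, Lemmas 2 and 4 give
$$\|\delta\|_g+\|\rho_j\|_g=O(E).\tag{4}$$

It remains to handle tests that do not vanish on $A_j$. On $W=B_j(X,t+l)$ we have $g\ge\min\{l/8,d_j(\cdot,A_j)\}$. Let $A'=A_j\cap B_j(X,t)$. The functions $\chi_v$ for $v\in A'$ are positive on disjoint subsets of $W$.

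Take an integral optimal plan for $\|\delta\|_g$. A matched pair $x,x'$ contributes at most $4d_j(x,x')/l$ in total absolute value to the numbers $\langle\chi_v,\delta\rangle$. An unmatched unit at $x$ with $\chi_v(x)>0$ contributes a number within $2d_j(x,v)/l\le8g(x)/l$ of an integer. Therefore
$$l\sum_{v\in A'}\mathrm{dist}(\langle\chi_v,\delta\rangle,\mathbb Z)=O(E).$$
By Step 2, $|\langle\chi_v,\rho_j\rangle|=\mathrm{dist}(\langle\chi_v,\rho_j\rangle,\mathbb Z)$. Every signed sum $\sum_{v\in A'}\pm\frac l2\chi_v$ is a test under $h$, so replacing $\delta$ by $\rho_j$ costs only $O(E)$. Hence
$$l\sum_{v\in A'}|\langle\chi_v,\rho_j\rangle|=O(E).\tag{5}$$

Now let $\psi$ be a test under $\mathrm{cone}(X,t)$. The function $\psi-\sum_{v\in A'}\psi(v)\chi_v$ is $O(1)$-Lipschitz, is bounded by $O(l)$, and vanishes on $A_j$ and outside $W$. It is thus a constant multiple of a test under $g$. Equations (4) and (5) finish the proof. ∎

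Define the computable quantity
$$Q=\Delta+\sum_j\Big(l_j|P_j|+\Phi_j(P_j,K^2l_j/2)\Big).$$

**Lemma 6.** *For a sufficiently small constant $\eta$, either $Q=O(\Delta)$ or we obtain a cut.*

*Proof.* Let $W_j$ be the union of the balls $B_j(v,4l_{j+1})$ for hot $v\in N_j$ and the balls $B_j(v,K^2l_j)$ for loud $v\in P_j$.

The balls of the hot points of $N_j$ are disjoint, and each has $E_j$-value $\Omega(l_j)$ by Lemma 5. The other points of $N_j$ were loud at level $j-1$. Their balls in $W_{j-1}$ are also disjoint, and each has $E_{j-1}$-value $\Omega(l_{j-1})$. So
$$l_j|N_j|=O\big(E_j(W_j)+E_{j-1}(W_{j-1})\big).$$
We have $|P_0|\le n$ and $|P_j|\le|N_j|+|N_{j-1}|$ for $j\ge1$. Apply (1) with one cone for the set of loud centers and one for each other center. With Lemma 5 this gives $\Phi_j(P_j,K^2l_j/2)\le2l_j|P_j|+O(E_j(W_j))$. Thus $Q=O(\Delta+\sum_jE_j(W_j))$.

We claim that a point $p\in W_j$ is not in $W_i\setminus\Omega_i$ for any $i\ge j+2$.

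- If $p$ lies in the ball of a hot center, it is contracted at level $j$.
- If it lies in the ball of a loud center that remains eligible at level $j+1$, that center is marked. Then $p$ is contracted at level $j+1$.
- If the loud center becomes ineligible, then $d_{j+1}(p,D)\le2K^3l_{j+1}$. Distances to $D$ never increase, and $W_i$ is at distance at least $K^3l_i/2$ from $D$ at level $i$. So $p\notin W_i$.

It follows that $\sum_j\nu(W_j\setminus\Omega_j)\le2\Delta$. With $a=\sum_jl_j\mathbf 1_{W_j\cap V}$, we get $Q\le C_1(\Delta+\langle a,s^*\rangle)$ for an absolute constant $C_1$. Step 1(b) gives $\langle a,s\rangle\le\eta\sum_jl_j|P_j|\le\eta Q$.

Fix $\eta=\min\{1/(2C_1),\varepsilon/8\}$. Then $Q\le2C_1(\Delta+\langle a,s^*-s\rangle)$. Since $\|a\|_\infty\le\Lambda$, the vector $a$ is a cut whenever $Q>4C_1\Delta$. ∎

From now on assume $Q=O(\Delta)$. In particular, $\sum_v\lambda(v)=O(\Delta)$.

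#### 2.3.3 Undoing the contractions

Let $d_H$ be the pseudometric on $V\cup\{o\}$ obtained from $d_0$ by giving the edges of $H$ length zero.

**Lemma 7.** *After Algorithm 1 we can extend $H$ so that $d_0(H)=O(\Delta)$ and*
$$d_H(x,x')\le2d_j(x,x')+168l_j\qquad\text{for all vertices }x,x'\text{ and all }j\le J.\tag{6}$$

*Proof.* We first bound the edges added in Step 1. In case (a), $\lambda(x)=l_j$ and $d_j(x,x')<K^3l_j$. By Lemma 3, the added length is at most a constant times the total size of the points entering $D$.

In case (b), $T$ contains a path from $x$ to $D$ or to $x'$. Since $d_0(x,x')\ge r(x)\ge d_0(x,D)$, we have $d_0(T)\ge d_0(x,D)\ge K^3l_j$. At most one point of $S$ is in $D$, so
$$d_0(T)\le(K^2+84)l_j+42\sum_{v\in S\setminus D}\lambda_v.$$
Hence $d_0(T)\le84\sum_{v\in S\setminus D}\lambda_v$, and the extra edge is no longer than this. Each point enters $D$ once, so Step 1 adds total length $O(\Delta)$.

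Next, while (6) fails for some $x,x',j$, add $T=\mathrm{Lift}(x,x')$ for that $j$. Since $d_0(T)\ge d_H(x,x')>2d_j(x,x')+168l_j$, Lemma 3 gives
$$d_0(T)\le84\Big(\sum_{v\in S}\lambda_v-l_j\Big).$$
Consider the sum, over components of $H$, of the largest size in the component. The merger decreases this sum by at least $\sum_{v\in S}\lambda_v-l_j$. The sum starts at $O(\Delta)$, which bounds the added length. There are at most $n$ mergers. ∎

**Lemma 8.** *We obtain either a cut, or $\bar z\in\mathbb Z^V$ and $0\le\sigma\le s$ with $\|\mu+\sigma-\bar z\|_r=O(\Delta)$ in the metric $d$.*

*Proof.* Let $z$, $\rho=\rho_J$, $D$ and $g=g_J=d_J(\cdot,D)/(4K^3)$ be as at the end of Algorithm 1. Put $\delta=y^*-z$. Norms in Parts 1 and 2 are taken in $d_J$, where (2) still holds.

*Part 1: the contracted instance.* Lemma 2, applied to $-\delta$ and $-\rho$, gives $\|-\delta\|_g^+\le20\|\mu-y^*\|^+\le20\Delta$. By (2),
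$$\|-\rho-s^*\|_g^+\le21\Delta.\tag{7}$$

We next bound $Z=\|\rho\|_g^+$. Let $r^*(x)=\min\{t:s^*(B_J(x,t))>\varepsilon\}$ and $g^*=\min\{g,r^*\}$. The vector $\rho+s^*$ is $(2\varepsilon,g^*)$-light. Lemma 2 and (2) give $\|\delta\|^+_{g^*}\le20\Delta$, and hence $\|\rho\|_{g^*}^+\le21\Delta$.

Take an optimal test $\phi$ and an optimal plan for $Z$, and set $\phi'=\min\{\phi,r^*\}$. Call the matched pairs and the unmatched positive masses the *items* of the plan. Let $m_x$ be the total cost of the items with an endpoint at $x$, so that $\sum_xm_x\le2Z$.

Each item contributes exactly its cost to $\langle\phi,\rho\rangle$. To $\langle\phi',\rho\rangle$ it contributes the same if $\phi'=\phi$ at its endpoints, and at least minus its cost otherwise. Both functions vanish on unmatched negative mass. Finally, $\phi'(x)<\phi(x)$ implies $s^*(U_x)>\varepsilon$, where $U_x=V\cap B_J^\circ(x,g(x))$. Therefore
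$$Z\le21\Delta+\langle a,s^*\rangle,\qquad a=\frac2\varepsilon\sum_xm_x\mathbf 1_{U_x}.$$
Lemma 4 gives $\langle a,s\rangle\le4\eta Z/\varepsilon\le Z/2$. If $Z>84\Delta$, then $\langle a,s^*-s\rangle\ge Z/4\ge\varepsilon\|a\|_\infty/16$, and $a$ is a cut. So assume
$$\|\rho\|_g^+\le84\Delta.\tag{8}$$

*Part 2: tests for $d_H$.* Let $\psi\ge0$ be 1-Lipschitz for $d_H$, with $\psi(o)=0$. Define
$$\psi_j(x)=\min_{x'\in V\cup\{o\}}\{\psi(x')+3d_j(x,x')\}.$$
Then $\psi=\psi_0\ge\psi_1\ge\dots\ge0$, and $\psi_j$ is 3-Lipschitz for $d_j$. By (6), the expression being minimized is at least $\psi(x)+d_j(x,x')-168l_j$. So $\psi-\psi_j\le168l_j$, and every minimizer satisfies $d_j(x,x')\le168l_j$.

If $\psi_{j+1}(x)<\psi_j(x)$, the path from $x$ to its minimizer uses a ball of level $j$. Hence $d_j(x,P_j)\le177l_{j+1}$. Since $K^2l_j/2=250l_{j+1}$, the function $(\psi_j-\psi_{j+1})/6$ is admissible in $\Phi_j(P_j,K^2l_j/2)$.

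Every signed sum $\sum_{v\in A_{j+1}}\pm\frac12l_{j+1}\chi_v$ of the level $j+1$ functions is admissible there too. The integer nearest to a number has at most twice its absolute value, so
$$l_{j+1}\sum_{x\in V}|\rho_{j+1}(x)-\rho_j(x)|\le4\Phi_j(P_j,K^2l_j/2).$$
Consequently
$$\langle\psi-\psi_J,\rho\rangle=\sum_{j<J}\Big(\langle\psi_j-\psi_{j+1},\rho_j\rangle+\langle\psi-\psi_{j+1},\rho_{j+1}-\rho_j\rangle\Big)$$
has absolute value $O(Q)=O(\Delta)$.

The function $\psi_J$ vanishes on $D$, so $\psi_J/(12K^3)$ is a nonnegative test under $g$. By (7), (8) and $\psi_J\le\psi$,
$$\langle\psi,\rho\rangle\le O(\Delta),\qquad\langle\psi,-\rho\rangle\le O(\Delta)+\langle\psi,s^*\rangle.\tag{9}$$

*Part 3: the original metric.* Let $\psi$ now range over all functions that are 1-Lipschitz for $d_H$ and vanish at $o$. LP duality gives
$$\min_{0\le\sigma\le s}\max_\psi\langle\psi,\rho+\sigma\rangle=\max_\psi\big(\langle\psi,\rho\rangle-\langle\psi^-,s\rangle\big).$$
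Apply (9) to $\psi^+$ and $\psi^-$ for a maximizer $\psi$. The value is at most $C_2\Delta+\langle\psi^-,s^*-s\rangle$ for a constant $C_2$. If it exceeds $(C_2+1)\Delta$, then $\psi^-$ is a cut, since $\psi^-\le\Lambda$.

Otherwise we obtain $\sigma$ and a flow on $V\cup\{o\}$ whose net outflow on $V$ is $\mu+\sigma-z$ and whose cost outside $H$ is $O(\Delta)$. On each edge of $H$, keep only the fractional part of the net flow. The total cost is now $O(\Delta)+d_0(H)=O(\Delta)$. The net outflows have changed by integers, so they equal $\mu+\sigma-\bar z$ for an integer vector $\bar z$. ∎

The next lemma is all that we need from the skeleton. From here on, all distances are in $d$.

**Lemma 9.** *Given $\bar z$ and $\sigma$, we can compute $\mu'\in\mathbb R^V$ such that, for some $z^*\in\mathbb Z^V$,*
$$\|\mu-\mu'\|+\|y^*-z^*\|+\langle r,(\mu'-z^*)^+\rangle=O(\Delta).$$

*Proof.* Let $e$ be the unmatched part in an optimal plan for $\|\mu+\sigma-\bar z\|_r$, and put $\mu'=\bar z-\sigma+e$. Then $\|\mu-\mu'\|+\langle r,|e|\rangle=O(\Delta)$.

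By the definition of $r$, the vector $\sigma$ is $(\eta,r)$-light. Lemma 2 gives
$$\|\bar z-y^*\|_r^+\le20\big(\|\bar z-\sigma-\mu\|_r+\|\mu-y^*\|^+\big)=O(\Delta).$$
Let $e'$ be the unmatched part in an integral optimal plan for the left side, and put $z^*=\bar z-e'$. Then $\|y^*-z^*\|+\langle r,(e')^+\rangle=O(\Delta)$ and $\mu'-z^*\le e+e'$. ∎

### 2.4 Constructing the Meta-clusters

Let $m=\lceil4/\eta\rceil$ and $\kappa=6m$. For $t\ge0$, join $x,x'\in V$ when $\max\{d(x,x'),r(x),r(x')\}\le t$. A component $S$ of this graph is a *cluster at time $t$* if $\kappa t<R(x)$ for all $x\in S$.

The clusters form a laminar family containing all singletons. Its maximal members are called *blocks*. Let $w_S$ be the length of time for which $S$ is a cluster. A point $x$ lies in a cluster exactly at the times $0\le t<\omega(x)$, where $\omega(x)=\sum_{S\ni x}w_S$.

Scan the points by nondecreasing $R$. Make $x$ a *leader* if no earlier leader is within $10R(x)$ of it. Attach each block to a nearest leader. For a leader $b$ and $t\ge2R(b)$, the union $G(b,t)$ of its blocks that meet $B(b,t)$ is a *meta-cluster*. The *core* of this meta-cluster is $B_G=B(b,R(b))$, and $s(B_G)\ge4$. Clusters and meta-clusters together form a laminar family.

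**Lemma 10.** *(i) A cluster at time $t$ containing $x$ lies in $B(x,\kappa t/2)$, and $R(x)/(2\kappa)\le\omega(x)\le R(x)/\kappa$.*

*(ii) Every meta-cluster of a leader $b$ contains $B(b,2R(b))$.*

*(iii) The smallest meta-cluster containing $x$ has diameter $O(R(x))$.*

*Proof.* (i) Let $0<\kappa t<R(x)$, and suppose the component of $x$ leaves $B(x,3mt)$. It then has a point at distance in $((3k-1)t,3kt]$ from $x$ for each $k=1,\dots,m$. The balls of radius $t$ around these points are disjoint, and each has $s$-mass above $\eta$. This gives $R(x)\le(3m+1)t$, a contradiction.

If $t<R(x)/(2\kappa)$, the component thus lies in $B(x,R(x)/4)$. There $R\ge3R(x)/4>\kappa t$, so the component is a cluster. The upper bound on $\omega$ holds by definition.

(ii) By (i), the block of a point $p$ lies in $B(p,R(p)/2)$. So a block meeting $B(b,t)$, with $t\ge2R(b)$, lies in $B(b,2t)$. Other leaders are more than $10R(b)$ from $b$. Hence every block meeting $B(b,2R(b))$ is attached to $b$.

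(iii) The block of $x$ is within $10R(x)$ of its leader $b$. Thus $d(x,b)\le11R(x)$ and $R(b)\le12R(x)$. So $x\in G(b,24R(x))\subseteq B(b,48R(x))$. ∎

Think of $q\in\mathbb R^V$ as supply minus demand, and define
$$\Psi(q)=\sum_{\text{clusters }S}w_S\max\{0,-q(S)\}.$$

**Lemma 11.** *For every $q$ there is a vector $\tilde q$ with the same sum on each block and with $\|q-\tilde q\|+\langle R,\tilde q^-\rangle=O(\Psi(q))$. If $q(G)\ge0$ for every meta-cluster $G$, then $\|-q\|^+=O(\Psi(q))$.*

*Proof.* Whenever a cluster forms, cancel as much deficit against surplus inside it as possible. Let $\tilde q$ be what remains. Then $\Psi(q)$ is the time integral of the uncancelled deficit lying in clusters.

A unit cancelled at time $t$ contributes $t$ to this integral and travels at most $\kappa t/2$. A unit at $x$ that is never cancelled contributes $\omega(x)\ge R(x)/(2\kappa)$. This proves the first claim.

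For the second, process each leader's meta-clusters from the smallest up. Since $\tilde q(G)\ge0$, all remaining deficit in $G$ can be cancelled inside $G$. By Lemma 10(iii), this costs $O(\langle R,\tilde q^-\rangle)$. ∎

### 2.5 Meeting the Budget

#### 2.5.1 Formulating the circulation problem

The network has a root and one node for each cluster and each meta-cluster. Identify $x\in V$ with the cluster $\{x\}$. A set that is both a block and a meta-cluster gets two nodes, the meta-cluster being the parent. There are three kinds of arcs.

- A *facility arc* goes from the root to each facility $i$. It carries $y_i\in[0,1]$ at no cost.
- A *transport arc* goes from each $x\in V$ to each other $x'\in V$. It carries nonnegative flow at unit cost $d(x,x')$.
- A *set arc* goes from each set $S$ to its parent in the laminar family, or to the root if it has none. It carries a flow $X_S$ of either sign. Meta-cluster arcs are free. A cluster arc costs $w_S(\mu'(S)-X_S)^+$ at integer values, interpolated linearly between them.

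All arc costs are nonnegative and convex, with integer breakpoints. So under integer bounds a minimum cost circulation can be taken integral.

For a circulation $X$, put $f(X)=\sum_if_iy_i$. Let $z$ be the vector obtained by moving $y$ along the transport arcs. Then $X_S=z(S)$ for every set arc. If $X$ is integral, its cost is at least $\|y-z\|+\Psi(z-\mu')$. For each meta-cluster put $\beta_G=\lceil\mu'(G)\rceil+1$.

**Lemma 12.** *For a known bound $M=O(\Delta)$, there is an integral circulation $X^*$ with $f(X^*)\le\mathcal B$, $\mathrm{cost}(X^*)\le M$ and*
$$X_G^*\ge\beta_G+s^*(B_G)-3\qquad\text{for every meta-cluster }G.$$

*Proof.* Put $q=z^*-\mu'$. By (2) and Lemma 9, $\|q-s^*\|=O(\Delta)$. So $q^+$ can be transported onto $q^-+s^*$ at cost $O(\Delta)$.

The net deficit of a cluster is at most the amount delivered to its part of $q^-$ from outside. A unit delivered from $x'$ to $x$ comes from outside only at times below $d(x,x')+r(x)$. Hence $\Psi(q)\le O(\Delta)+\langle r,q^-\rangle=O(\Delta)$. Opening $y^*$ and moving it to $z^*$ is therefore an integral circulation of cost $O(\Delta)$.

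Take $\tilde q$ from Lemma 11, and transport $\tilde q^+$ onto $\tilde q^-+s^*$ at cost $O(\Delta)$. Select two kinds of moves from this transport:

- moves that deliver to $\tilde q^-$;
- moves that deliver to $s^*$ in a core $B(b,R(b))$ from outside $B(b,2R(b))$.

Applying these moves to $\tilde q$ gives a nonnegative vector with mass at least $s^*(B(b,R(b)))$ in each $B(b,2R(b))$. Add the same moves to the circulation. Meta-clusters are unions of blocks, so Lemma 10(ii) shows that now $X_G\ge\mu'(G)+s^*(B_G)$.

A unit moved from $x$ to $x'$ adds at most $d(x,x')+\omega(x)$ to the cost, and $\omega(x)\le R(x')+d(x,x')$. For moves of the first kind, the terms $R(x')$ sum to $\langle R,\tilde q^-\rangle=O(\Delta)$. For the second kind, $R(x')\le2R(b)\le2d(x,x')$. So the cost remains $O(\Delta)$.

Finally, fix the facility arcs at $y^*$, impose the bounds $X_G\ge\lfloor\mu'(G)+s^*(B_G)\rfloor$, and take an integral minimum cost circulation. ∎

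#### 2.5.2 Obtaining an integrally open solution

**Lemma 13.** *In polynomial time we can find one of the following:*

*(i) an integral circulation $X$ with $f(X)\le\mathcal B$, $\mathrm{cost}(X)\le4M$ and $X_G\ge\beta_G-1$ for all $G$;*

*(ii) numbers $\pi_G\ge0$ with $\sum_G\pi_G(X_G^*-\beta_G)<0$.*

*Proof.* Call $X$ *valid* if $X_G\ge\beta_G$ for all $G$. If no valid circulation costs at most $M$, LP duality gives $\pi\ge0$ with
$$\mathrm{cost}(Y)-\sum_G\pi_G(Y_G-\beta_G)>M$$
for every circulation $Y$. Taking $Y=X^*$ gives (ii).

Otherwise start with a valid integral $X$ of cost at most $M$. As long as $f(X)>\mathcal B$, we keep $X$ valid with $\mathrm{cost}(X)<2M$.

Let $n_1=O(n)$ be the number of nodes. Transport arcs cost at least $\Delta/(2n)$ per unit, so their total flow in $X$ and $X^*$ is $O(n)$. Thus $X^*-X$ is a sum of at most $n_2=O(n^2)$ simple unit cycles, each changing arcs only in the direction of $X^*$. Put
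$$\theta=\frac{f(X)-\mathcal B}{2M-\mathrm{cost}(X)},\qquad\xi=\frac{\theta M}{2n_1n_2}.$$

A *step* is a residual arc that changes one flow by $\pm1$. It is *blocked* if it lowers some $X_G$ below $\beta_G$. Its *length* is the positive part of its change in cost, and its *value* is its change in $f+\theta\cdot\mathrm{cost}$.

Cycles of steps are always simple, so they close at most one facility. Two opposite steps on the same arc have nonnegative total value, by convexity, and we discard such cycles. Call an open facility *removable* if some cycle of length at most $M$ closes it and opens nothing. This cycle may use blocked steps. Removability is a shortest path computation.

*One iteration.* If a removable facility has $f_i\ge f(X)-\mathcal B$, apply its cycle and return (i). Otherwise perform two searches for an unblocked cycle of value at most $-\xi$.

- *Search A.* Round lengths down to multiples of $M/n_1$. By dynamic programming, find an unblocked closed walk of least value with at most $n_1$ steps and rounded length at most $M$. If its value is at most $-n_1\xi$, it contains a cycle of value at most $-\xi$ and length at most $2M$. If not, every unblocked cycle of length at most $M$ has value above $-n_1\xi$.
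- *Search B.* Delete the blocked steps and the steps closing nonremovable facilities. Add $\xi$ to each remaining value and look for a negative cycle. If there is none, we obtain node potentials under which the original value of every remaining step reduces to at least $-\xi$.

*If a search succeeds,* apply its cycle. The result $X'$ is valid and
$$f(X')-\mathcal B\le\theta(2M-\mathrm{cost}(X'))-\xi.$$
Suppose $f(X')\le\mathcal B$. The closed facility then has $f_i\ge f(X)-\mathcal B$, so it was not removable. The cycle came from Search A, hence $\mathrm{cost}(X')\le4M$ and we return (i).

Otherwise $\mathrm{cost}(X')<2M$, and the new ratio is at most $(1-1/(4n_1n_2))\theta$. The ratio starts at no more than $\sum_if_i/M$, and it is at least $1/(2M)$ while the budget is exceeded. So there are polynomially many iterations.

*If both searches fail,* define $\pi$ as follows. When $X_G=\beta_G$, let $\pi_G$ be the positive part of the reduced value of the step raising $X_G$. Otherwise let $\pi_G=0$. The two steps on a meta-cluster arc have opposite reduced values. Hence every cycle $Y$ that closes no nonremovable facility, whether blocked or not, satisfies
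$$\mathrm{value}(Y)\ge-n_1\xi+\sum_G\pi_GY_G.\tag{10}$$

Now take a cycle $Y$ in the decomposition of $X^*-X$. By convexity and nonnegativity of the arc costs, its length is at most $\mathrm{cost}(X^*)\le M$.

Suppose $Y$ closes a nonremovable facility $i$. Then it visits no meta-cluster node. Indeed, otherwise we could descend from the root along free arcs to the last such node and continue along $Y$, which would make $i$ removable. So $Y$ is unblocked and all $Y_G$ vanish. The failure of Search A gives (10) in this case too.

By convexity, the values of the cycles of $X^*-X$ sum to at most
$$f(X^*)-f(X)+\theta\big(\mathrm{cost}(X^*)-\mathrm{cost}(X)\big)\le-\theta M.$$
Summing (10) yields $\sum_G\pi_G(X^*_G-\beta_G)\le-\theta M+n_1n_2\xi<0$, which is (ii). ∎

*Proof of Lemma 1.* Section 2.3 gives a cut or the vector $\mu'$. In the latter case, apply Lemma 13.

In outcome (i), $y$ is within budget and $z(G)\ge\mu'(G)$ for all $G$. By Lemmas 9 and 11,
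$$\|\mu-y\|^+\le\|\mu-\mu'\|+\|\mu'-z\|^++\|z-y\|=O(\Delta+M)=O(\Delta).$$

In outcome (ii), Lemma 12 gives $\sum_G\pi_G(s^*(B_G)-3)<0$, while $s(B_G)\ge4$ for every $G$. So $a=-\sum_G\pi_G\mathbf 1_{B_G}$ satisfies $\langle a,s^*-s\rangle\ge\sum_G\pi_G\ge\|a\|_\infty>0$. It is a cut. ∎

## 3 Capacitated $k$ Facility Location Problem

*Proof of Theorem 2.* Let $p_i\ge0$ be the opening costs. Set $f_i=1$ for each real facility and $\mathcal B=k$. Guess $\Delta$ for the whole objective, divided by $u$ as before. Inequality (2) still holds, so Sections 2.1–2.4 are unchanged.

Give the arc of each real facility $i$ the cost $p_iy_i/u$. This increases the bound $M$ of Lemma 12 by at most $\Delta$. Arc costs remain nonnegative and convex, and meta-cluster arcs remain free, so Lemma 13 applies. Its bound $4M$ now also covers the opening costs. ∎

Corollary 1 is the case $p=0$. For soft capacities, where a facility may be opened several times, make $|\mathcal C|$ copies of each facility.

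## 4 Conclusion

With uniform hard capacities, knapsack median, $k$-facility location and $k$-median all have constant factor approximations that satisfy every constraint.

Two questions are left open. The first is to obtain a small constant. The second is the case of non-uniform capacities, which our proof does not cover. Lemma 2 and the circulation problem both rely on every facility supplying the same unit of capacity.

## References

1. M. Adamczyk, J. Byrka, J. Marcinkowski, S. M. Meesum, M. Włodarczyk. Constant-factor FPT approximation for capacitated $k$-median. ESA 2019.
2. H.-C. An, M. Singh, O. Svensson. LP-based algorithms for capacitated facility location. FOCS 2014.
3. J. Byrka, K. Fleszar, B. Rybicki, J. Spoerhase. Bi-factor approximation algorithms for hard capacitated $k$-median problems. SODA 2015.
4. J. Byrka, B. Rybicki, S. Uniyal. An approximation algorithm for uniform capacitated $k$-median problem with $1+\epsilon$ capacity violation. IPCO 2016.
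5. R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA 2000.
6. M. Charikar, S. Guha, É. Tardos, D. Shmoys. A constant-factor approximation algorithm for the $k$-median problem. STOC 1999.
7. K. Cheng, G. Mo, H. Ding. Constant-factor approximation for capacitated clustering in low dimension with $(1+\varepsilon)k$ centers. arXiv:2610.40625, 2026.
8. H. Dai, S. Li. Simpler algorithms for capacitated $k$-median with $(1+\epsilon)$-violations using new inequalities. arXiv:2610.23348, 2026.
9. G. Demirci, S. Li. Constant approximation for capacitated $k$-median with $(1+\epsilon)$-capacity violation. ICALP 2016.
10. M. Goemans, D. Williamson. A general approximation technique for constrained forest problems. SIAM J. Comput. 24, 1995.
11. S. Grover, N. Gupta, S. Khuller, A. Pancholi. Constant factor approximation algorithm for uniform hard capacitated knapsack median problem. FSTTCS 2018; arXiv:1606.08022.
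12. L. Guo, K. Liao, H. Shen, P. Li. Efficient approximation algorithms for computing $k$ disjoint restricted shortest paths. SPAA 2015.
13. K. Jain, M. Mahdian, A. Saberi. A new greedy approach for facility location problems. STOC 2002.
14. R. Jerrard. Lower bounds for generalized Ginzburg–Landau functionals. SIAM J. Math. Anal. 30, 1999.
15. R. Krishnaswamy, A. Kumar, V. Nagarajan, Y. Sabharwal, B. Saha. The matroid median problem. SODA 2011.
16. A. Kumar. Constant factor approximation algorithm for the knapsack median problem. SODA 2012.
17. S. Li. On uniform capacitated $k$-median beyond the natural LP relaxation. SODA 2015.
18. S. Li. Approximating capacitated $k$-median with $(1+\epsilon)k$ open facilities. SODA 2016.
19. J.-H. Lin, J. S. Vitter. $\epsilon$-approximations with minimum packing constraint violation. STOC 1992.
20. E. J. McShane. Extension of range of functions. Bull. Amer. Math. Soc. 40, 1934.
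21. T. Motzkin, I. Schoenberg. The relaxation method for linear inequalities. Canad. J. Math. 6, 1954.
22. E. Sandier. Lower bounds for the energy of unit vector fields and applications. J. Funct. Anal. 152, 1998.
23. A. Vakilian. Tight approximations for pairwise fair clustering via scalar repair on tree embeddings. arXiv:2611.40409, 2026.
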